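# On Menu Sizes for Selling Independent Goods

Claude

*Autonomous unpublished manuscript*

**Abstract.** A seller offers $d$ goods to one additive buyer whose values are independent and possibly unbounded. Babaioff, Gonczarowski and Nisan showed that a finite menu of lotteries always earns a $1-\varepsilon$ fraction of the optimal revenue. The known bounds on its worst-case size are $(\log d/\varepsilon)^{O(d)}$ from above, and $\Omega(\varepsilon^{-1/4})$ and, for $\varepsilon\le 1/d$, $2^{\Omega(d)}$ from below. We prove that the size is $\Theta(\varepsilon^{-d})$ for every fixed $d\ge2$. The lower bound holds for i.i.d. values in $[1,2]$, which settles Gonczarowski's question for product and i.i.d. distributions. We also let $d$ grow. For $\varepsilon\le d^{-c}$, with $c$ an absolute constant, the size is $\varepsilon^{-\Theta(d)}$, so nearly optimal selling takes $\Theta(d\log(1/\varepsilon))$ bits of communication. The proofs adapt bucketing and curvature arguments from one-dimensional $k$-median coresets.

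## 1 Introduction

A single good is sold optimally by posting one price [Mye81]. With two goods, the optimal mechanism can need infinitely many lotteries, even when the values are i.i.d. [DDT17]. A seller therefore has to trade revenue against simplicity. The basic measure of simplicity is the *menu size*, the number of options offered to the buyer [HN19]. Its logarithm is the deterministic communication needed to run the mechanism [BGN17].

Independence is the standard assumption under which this trade-off is meaningful. For unbounded correlated values, no bound on the menu size guarantees any fixed fraction of the optimal revenue [HN19]. For independent values, a bounded menu guarantees any fraction below one [BGN17]. The rate of convergence has remained unknown, already for two i.i.d. goods [Gon18].

**Question 1.** *How many menu entries are needed to earn a $1-\varepsilon$ fraction of the optimal revenue from $d$ independent goods?*

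### 1.1 Problem Definitions and Previous Results

**Menus.** A menu is a set of entries $(q,p)\in[0,1]^d\times\mathbb R_{\ge0}$ that contains the null entry $(0,0)$. A buyer of type $x\in\mathbb R^d_{\ge0}$ gets utility $q\cdot x-p$ from an entry. A *mechanism* measurably assigns to each type an entry $(q(x),p(x))$ of maximum utility $u(x)$. For a random type $X$, let $\mathrm{Rev}(X)$ be the supremum of $\mathbb E[p(X)]$ over all mechanisms. Let $\mathrm{Rev}_m(X)$ be the supremum over those with at most $m$ non-null entries.

**Definition 1.1 (Revenue approximation complexity [BGN17]).** $\mathsf C(d,\varepsilon)$ is the least $m$ such that $\mathrm{Rev}_m(X)\ge(1-\varepsilon)\mathrm{Rev}(X)$ for every $X$ with $d$ independent coordinates.

Babaioff, Gonczarowski and Nisan [BGN17] prove $\mathsf C(d,\varepsilon)\le(\log d/\varepsilon)^{O(d)}$ and $\mathsf C(d,1/d)\ge2^{\Omega(d)}$. For two goods with values in $[0,1]$ and additive loss $\varepsilon$, Hart and Nisan [HN19] give menus of size $O(\varepsilon^{-4})$. Gonczarowski [Gon18] improves this to $O(\varepsilon^{-2})$ under a hazard-rate condition and proves a lower bound of $\Omega(\varepsilon^{-1/4})$. He leaves the tight bound open, explicitly including the product and i.i.d. cases.

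### 1.2 Our Results

We answer Question 1 up to a constant factor for every fixed $d\ge 2$. For growing $d$ and polynomially small $\varepsilon$, we answer it up to a constant in the exponent.

**Table 1.** Menu sizes for independent goods. Here $c$ is an absolute constant.

| Parameters | Best known upper bound | Best known lower bound | Our results |
|---|---|---|---|
| fixed $d\ge2$ | $\varepsilon^{-O(d)}$ [BGN17] | $\Omega(\varepsilon^{-1/4})$ [Gon18] | $\Theta(\varepsilon^{-d})$ (Thms. 2.1, 2.6) |
| $d=2$, i.i.d. in $[0,1]$, additive loss | $O(\varepsilon^{-4})$ [HN19] | $\Omega(\varepsilon^{-1/4})$ [Gon18] | $\Theta(\varepsilon^{-2})$ (Thms. 2.1, 2.6) |
| all $d\ge2$, $\varepsilon\le d^{-c}$ | $\varepsilon^{-O(d)}$ [BGN17] | $2^{\Omega(d)}+\Omega(\varepsilon^{-1/4})$ [BGN17, Gon18] | $\varepsilon^{-\Omega(d)}$ (Thm. 3.1) |

For fixed $d$, the communication complexity is therefore $d\log_2(1/\varepsilon)+O_d(1)$, and bounded i.i.d. values are as hard as arbitrary independent ones. For $\varepsilon\le d^{-c}$, the complexity is $\Theta(d\log(1/\varepsilon))$, whereas the previous lower bound was $\Omega(d+\log(1/\varepsilon))$.

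### 1.3 Technical Overview

**The bucket framework for one-dimensional coresets.** On the line, the 1-median cost is a convex function of the center, and a coreset replaces it by a function with few linear pieces. The error of a bucket of points is at most its change in slope times its length, up to a constant [HK05]. Huang, Huang, Huang and Wu [HHHW23] cut off the tails, split the rest into blocks by cost, and give *each block its own error budget*. They count the buckets by Cauchy–Schwarz.

Their lower bound for 2-median uses decaying weights to keep the cost stable. It then exhibits curvature that a function with few pieces cannot follow. The buyer's utility is also convex, and a menu is its set of linear pieces. We carry both ideas over to this setting.

**Adaptive errors for independent values.** We split the types into dyadic boxes. By independence, the probability of a box is at most inversely proportional to its volume, so large boxes can afford large errors. With the right budgets, the losses and the leading bucket counts both form geometric series. Inside a box we bucket by position plus slope, as in the polytope approximation of Dudley [Dud74]. Our treatment of the tails follows [BGN17].

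**Hardness for i.i.d. values.** We use a discretized power law on a grid of spacing $h\approx\varepsilon$. Up to a small reward for utility, its revenue is a constant minus boundary terms and a charge for curvature *between* grid points. This identity is a dual flow in the sense of [DDT17, CDW16], and bounding violations of complementary slackness is the approach of [Gon18].

The new ingredient is a slightly irregular grid. A menu with about $h^{-d}$ entries can still avoid nearly all of the charge. A utility function that is locally affine in even one direction cannot, because sliding along that direction moves its kinks off the grid. The curvature must therefore sit where the slopes vary in all $d$ directions. Hölder's inequality turns this into a count of entries.

**Many goods.** Two auxiliary goods force the utility for the other $d-2$ goods to be nearly a paraboloid on a slice of types. One creates a participation margin, as in [RS02], and the other makes the buyer's utility expensive to the seller. The allocation on that slice then reveals $\Omega(d)$ values to polynomial accuracy.

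### 1.4 Other Related Work

**Simple mechanisms.** Selling separately or as one bundle earns a constant fraction of the optimum for independent goods [BILW14]. Menus for bounded values are obtained by discounting and rounding in [HN19, DHN14].

**Menu sizes in other models.** Polygon approximation gives menu bounds for the FedEx problem [SSW18]. Symmetric menus for unit-demand buyers are studied in [KMSSW19], and budget-constrained buyers in [CM26].

## 2 Tight Menu Sizes for a Fixed Number of Goods

In this section, constants hidden by $O$, $\Omega$ and $\lesssim$ depend only on $d$.

### 2.1 Optimal Menu Size for Independent Goods

**Theorem 2.1 (Upper bound).** *For every fixed $d\ge2$, $\mathsf C(d,\varepsilon)=O(\varepsilon^{-d})$.*

**Useful notations and facts.** The function $u$ is convex and $q(x)$ is a subgradient at $x$. If the entry $(q',p')$ is optimal at $y$, then comparing it with $(q(x),p(x))$ at $y$ gives
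$$u(x)-(q'\cdot x-p')\le(q(x)-q')\cdot(x-y).\tag{1}$$

**Fact 2.2.** *For one good, $\mathrm{Rev}(X)=\sup_t t\Pr[X\ge t]$ [Mye81]. For independent groups of goods, $\mathrm{Rev}(X,Y)\le2(\mathrm{Rev}(X)+\mathrm{Rev}(Y))$ [HN17]. Hence $\mathrm{Rev}(X)\le2^d\sum_i\mathrm{Rev}(X_i)$ for independent goods.*

The next lemma is the standard "nudge"; see [HN19].

**Lemma 2.3 (Discounting).** *Suppose an entry of price $p$ is within $\Delta$ of optimal for $x$ in a finite menu. If all prices are multiplied by $1-\varepsilon$, then $x$ pays at least $(1-\varepsilon)(p-\Delta/\varepsilon)$.*

*Proof.* Let $v$ be the old utility of $x$, and let $p'$ be the old price of its new choice. Then $v+\varepsilon p'\ge v-\Delta+\varepsilon p$. ∎

If $\max_i\mathrm{Rev}(X_i)$ is $0$ or $\infty$, a single entry suffices. Otherwise we scale it to $1$, so that $\Pr[X_i\ge t]\le1/t$ and $\mathrm{Rev}(X)\ge1$. Fix a mechanism with $\mathbb E[p(X)]\ge\mathrm{Rev}(X)-\varepsilon$. Assume that $1/\varepsilon$ is a power of two, and put $A=\varepsilon^{-1}$, $H=\varepsilon^{-3}$ and $H'=\varepsilon^{-4}$. We distinguish

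- the *core* $[0,H]^d$;
- the *near arms* $N_i=\{H<x_i\le H',\ x_k\le A\text{ for }k\ne i\}$;
- the *far arms* $T_i=\{x_i>H',\ x_k\le A\text{ for }k\ne i\}$.

Let $I_0=[0,1]$ and $I_j=(2^{j-1},2^j]$. The core and the near arms are unions of *blocks* $B_{\mathbf j}=\prod_kI_{j_k}$. With $|\mathbf j|=\sum_kj_k$, independence gives $\Pr[B_{\mathbf j}]\le2^{d-|\mathbf j|}$. The error budget of $B_{\mathbf j}$ is
$$\delta_{\mathbf j}=\varepsilon^2\,2^{3|\mathbf j|/4}.$$

**Algorithm 1 (for Theorem 2.1).**

1. Split each block of the core and the near arms into buckets according to the integers $\big\lfloor(x_k2^{-j_k}+q_k(x))\sqrt{2^{j_k}/\delta_{\mathbf j}}\big\rfloor$, for $k=1,\dots,d$.
2. In each nonempty bucket, pick a representative whose price is within $\varepsilon$ of the supremum over the bucket. Also make $H'e_i$ a representative of $N_i$.
3. Let $M$ contain the null entry and the entries of all representatives. For a representative of $N_i$, set the allocation of every good other than $i$ to zero.
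4. For each $i$, let $(se_i,p^0)$ be an entry from $N_i$ with the largest $s$, and put $s'=\min(1,s+d\varepsilon)$. Let $\rho=\sup_{t\ge H'}t\Pr[X_i\ge t,\,X_i>H']\le1$, and let $r\ge H'$ attain $\rho$ up to $\varepsilon$. Add to $M$ the two *upgrades*
$$\big(s'e_i,\ p^0+(s'-s)H'\big),\qquad\big(e_i,\ p^0+(s'-s)H'+(1-s')r\big).$$
5. Return $M$ with all prices multiplied by $1-\varepsilon$.

**Lemma 2.4 (Buckets).** *If $x,y$ share a bucket of $B_{\mathbf j}$, then the entry of $y$ gives $x$ utility at least $u(x)-d\delta_{\mathbf j}$. The total number of buckets is $O(\varepsilon^{-d})$.*

*Proof.* Apply $ab\le(a+b)^2/4$ with $a=(x_k-y_k)2^{-j_k}$ and $b=q_k(x)-q_k(y)$. This gives $(x_k-y_k)(q_k(x)-q_k(y))\le\delta_{\mathbf j}/4$, and (1) proves the first claim.

The block has at most $\prod_k\big(1+2\varepsilon^{-1}2^{j_k/2-3|\mathbf j|/8}\big)$ buckets. Expand this product. A term with at least two nonconstant factors is $O(\varepsilon^{-d}2^{-|\mathbf j|/4})$, and these sum to $O(\varepsilon^{-d})$ over all blocks. Every other term is $O(\varepsilon^{-3/2})$, because $2^{j_k}\le\varepsilon^{-4}$. There are only $O(\log^d(1/\varepsilon))$ blocks, and $d\ge 2$. ∎

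**Lemma 2.5 (Far arms).** *The returned menu earns at least $(1-\varepsilon)\big(\mathbb E[p(X);T_i]-O(\varepsilon)\big)$ on $T_i$.*

*Proof.* Let $(q^1,p^1)$ be the entry of $H'e_i$, so that $q^1_i\le s$. The entry $(se_i,p^0)$ comes from a type $y\in N_i$, and
$$q_i^1y_i-p^1\le u(y)\le sy_i+dA-p^0.$$
Since $y_i\le H'$, it follows that $u(H'e_i)\le sH'-p^0+dA$.

Every entry $(q,p)$ of $M$, other than the two upgrades of good $i$, satisfies $q_iH'-p\le u(H'e_i)$. It also has $q_i\le s'$. Indeed, a core entry has $p\le dH$ and $q_iH'-p\le q^1_iH'$, so $q_i\le s+d\varepsilon$; the other cases are immediate. At $x\in T_i$ such an entry has utility at most
$$u(H'e_i)+s'(x_i-H')+dA,$$
which exceeds the utility of the first upgrade by at most $2dA$. So the better upgrade is within $2dA$ of optimal. By Lemma 2.3, $x$ pays at least
$$(1-\varepsilon)\big(p^0+(1-s')\,r\,\mathbf 1[x_i\ge r]-2dA/\varepsilon\big).\tag{2}$$

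We now bound the original revenue. Fix $x_{-i}\in[0,A]^{d-1}$. The function $\varphi(t)=u(t,x_{-i})-(st-p^0)$ is convex and nonnegative, with subgradient $\varphi'=q_i-s\le1-s$. Therefore
$$p(t,x_{-i})-p^0-dA\le t\varphi'(t)-\varphi(t)\le t\varphi'(t)^+-\int_0^t(\varphi')^+.$$
The last expression is $1-s$ times the payment of a one-good mechanism. Fact 2.2, applied to $X_i\mathbf 1[X_i>H']$, gives
$$\mathbb E[p(X_i,x_{-i});X_i>H']\le(p^0+dA)\Pr[X_i>H']+(1-s)\rho.$$
Compare this with the expectation of (2), using $\Pr[X_i>H']\le\varepsilon^4$ and $s'-s\le d\varepsilon$. ∎

*Proof of Theorem 2.1.* Let $x$ lie in a block $B_{\mathbf j}$ of the core or of a near arm. All its coordinates are at most $H'$, so no entry of $M$ gives it more than $u(x)$. The entry of its representative gives at least $u(x)-d\delta_{\mathbf j}$ in the core, and at most $dA$ less in a near arm. By Lemma 2.3, apart from the factor $1-\varepsilon$, these types lose at most
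$$\varepsilon+\sum_{\mathbf j}2^{d-|\mathbf j|}\frac{d\delta_{\mathbf j}}\varepsilon+\sum_i\Pr[N_i]\frac{dA}{\varepsilon}=O(\varepsilon).$$
Lemma 2.5 handles the far arms.

Every remaining type lies in an event $E=\{X_i>H,\ X_k>A\}$ with $i\ne k$. Conditioning on $E$ preserves independence, so Fact 2.2 gives
$$\mathbb E[p(X);E]\le2^d\sum_l\Pr[E]\,\mathrm{Rev}(X_l\mid E).$$
Each summand is at most $\max(\Pr[X_i>H],\Pr[X_k>A])\le\varepsilon$. The returned menu thus has $O(\varepsilon^{-d})$ entries and earns $(1-O(\varepsilon))\mathrm{Rev}(X)$. Rescaling $\varepsilon$ completes the proof. ∎

### 2.2 Tight Lower Bound on Menu Size for I.I.D. Goods

**Theorem 2.6 (Lower bound).** *Fix $d\ge2$. For every sufficiently small $\varepsilon$, there is an $X$ with $d$ i.i.d. coordinates in $[1,2]$ such that every mechanism earning at least $\mathrm{Rev}(X)-\varepsilon$ has $\Omega(\varepsilon^{-d})$ entries.*

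Since $\mathrm{Rev}(X)\le2d$, this gives $\mathsf C(d,\varepsilon)=\Omega(\varepsilon^{-d})$. Halving the values gives the second row of Table 1.

#### 2.2.1 Preparation

**Notations.** We choose a small $\delta>0$, then a large integer $L$, and finally let the grid spacing $h$ tend to $0$. Hidden constants do not depend on these choices, and $o(1)$ refers to $h\to0$. Put
$$\theta=\frac1L,\quad\sigma=\frac{\theta}{100d},\quad Q=\frac{2L}\sigma,\quad W=Q^d,\quad R=LW,\quad\tau=\frac{\sigma^2}{R^2W},\quad\lambda=\sqrt L,\quad\gamma=e^{-\delta\lambda/2}.$$
All of these are polynomial in $L$ or $1/L$, except $\gamma$, which decays faster than any power of $L$.

**Lemma 2.7 (Marks).** *There is a periodic $\chi:\mathbb Z\to\{0,1\}$ with $\chi_0=0$ such that, for all integers $j$ and $0<|w|\le W$,*
$$1\le\sum_{n=1}^L\chi_{j+nw}<L/d.$$

*Proof.* Take a prime $P\in(W,2W]$ and mark each residue modulo $P$ independently with probability $1/(2d)$. Each progression consists of $L$ distinct residues, so it fails with probability $e^{-\Omega(L)}$ by the Chernoff bound. There are $L^{O(1)}$ progressions modulo $P$, so some marking works. Shift it so that $0$ is unmarked. ∎

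We call an index $j$ *marked* if $\chi_j=1$.

**Hard instance.** Let $\Phi(t)=(t-1)+\frac\delta2(t-1)^2$. Let $N$ be a multiple of the period $P$, and put $h=\Phi(2)/N$. Define $a_j\ge1$ by
$$\Phi(a_j)=h(j-\theta\chi_j),\qquad 0\le j\le N+1.$$
Then $a_0=1$, $a_N=2$, and all gaps lie in $[h/2,2h]$. Put $\beta=(1+\gamma h)/d$. Each $X_i$ is supported on $a_0,\dots,a_N$, and its tails $F_j=\Pr[X_i\ge a_j]$ satisfy
$$a_j(F_j-F_{j+1})=\beta(a_{j+1}-a_j)F_{j+1},\qquad 0\le j<N.\tag{3}$$
It follows that $F_N\ge1/e$ and that every atom has probability $\Omega(h)$.

The *grid* is $\{a_0,\dots,a_N\}^d$. For a grid point $x$, let $x^i$ be obtained by advancing the $i$-th index by one. If $x_i<2$, define the *slack*
$$s_i(x)=u(x^i)-u(x)-q(x)\cdot(x^i-x)\ge0.$$

**Lemma 2.8 (Revenue identity).** *Every mechanism satisfies $\mathbb E[p]=2dF_N+\gamma h\,\mathbb E[u]-\mathrm{Loss}$, where*
$$\mathrm{Loss}=\sum_i\mathbb E\Big[2F_N\big(1-q_i(2,X_{-i})\big)+\beta u(1,X_{-i})+\beta\sum_{j<N}F_{j+1}s_i(a_j,X_{-i})\Big].$$

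*Proof.* Fix $X_{-i}$ and view everything as a function of the $i$-th coordinate. By (3),
$$\mathbb E[X_iq_i]=2F_Nq_i(2)+\beta\sum_{j<N}F_{j+1}\big(u(a_{j+1})-u(a_j)-s_i(a_j)\big).$$
Summation by parts gives $\sum_{j<N}F_{j+1}(u(a_{j+1})-u(a_j))=\mathbb E[u]-u(1)$. Now sum over $i$, and use $p=x\cdot q-u$ and $d\beta-1=\gamma h$. ∎

Let $u_0(x)=\big(1-\sum_i(2-x_i)\big)^+$ be the utility of selling the bundle at price $2d-1$. The following lemma is proved in Appendix A.

**Lemma 2.9 (A fine menu).** *Some mechanism has $\mathbb E[u]\ge\mathbb E[u_0]-O(\delta)$ and $\mathrm{Loss}\le\delta\gamma h$.*

#### 2.2.2 Proof of Theorem 2.6

Fix a mechanism with $m$ entries, counting the null entry, that earns at least $\mathrm{Rev}(X)-\delta\gamma h$.

**Lemma 2.10 (Near-optimal menus).** *We have $|u-u_0|\lesssim\delta$ on $[1,2]^d$, and $\sum_{x,i}s_i(x)\lesssim\gamma h^{2-d}$.*

*Proof.* Let $\mathbf 2=(2,\dots,2)$ and $b=\max_iu(\mathbf 2-e_i)$. Since $F_N\ge1/e$, we have $b\lesssim\mathrm{Loss}$. Also $u(\mathbf 2)\le b+1$. Convexity then gives $u\le u_0+b$ on the simplex spanned by $\mathbf 2$ and the points $\mathbf 2-e_i$. Monotonicity extends this bound to the cube.

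By Lemmas 2.8 and 2.9,
$$\gamma h\,\mathbb E[u_0+b-u]+\mathrm{Loss}\le O(\delta\gamma h)+\gamma hb.$$
The last term is at most $\mathrm{Loss}/2$ for small $h$. Hence $\mathrm{Loss}\lesssim\delta\gamma h$ and $\mathbb E[u_0+b-u]\lesssim\delta$.

The type $\mathbf 2$ has probability at least $e^{-d}$, so $u(\mathbf 2)\ge1-O(\delta)$. Since $u\ge0$ and all slopes lie in $[0,1]$, this gives $u\ge u_0-O(\delta)$. Finally, each slack has coefficient $\Omega(h^{d-1})$ in $\mathrm{Loss}$. ∎

Put $r=Rh$, $J=[2-\frac3{2d},2-\frac1{2d}]$ and $Z=r\mathbb Z^d\cap J^d$. Write
$$D(z;v)=u(z+v)+u(z-v)-2u(z).$$
For $z\in Z$ we use the following notions:

- the *cell* $B_z=z+[-7r,7r]^d$;
- the convex hull $K_z$ of the allocations of all entries that are optimal somewhere in $B_z$, and its diameter $\omega_z$;
- the *curvature* $\kappa_z=\min_iD(z;2re_i)$, which is at most $2r\omega_z$;
- the sum $\Sigma_z$ of all slacks at grid points of $B_z$.

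**Lemma 2.11 (Total curvature).** *For a suitable $\delta=\delta(d)$, we have $\sum_z\kappa_z\gtrsim r^{2-d}$ and $\sum_z\omega_z\lesssim r^{1-d}$.*

*Proof.* For a nonzero $v\in r\mathbb Z^d$ of length $O(r)$, the set $Z$ splits into $O(r^{1-d})$ maximal progressions with difference $v$. Along each of them, $\sum D(z;v)$ telescopes to the difference of the increments of $u$ at the two ends.

Since $D(z;\cdot)$ is convex and $re_1$ is the midpoint of $2re_i$ and $2r(e_1-e_i)$,
$$\kappa_z\ge2D(z;re_1)-\sum_{i>1}D\big(z;2r(e_1-e_i)\big).$$
Suppose that $u_0$ is affine along a line for a distance $\Omega(1)$ on both sides of a point, inside the cube. By convexity and Lemma 2.10, the slopes of $u$ and $u_0$ along the line differ there by $O(\delta)$.

The function $u_0$ is constant in the directions $e_1-e_i$. So the subtracted terms sum to $O(\delta r^{2-d})$ over $Z$. Next, $\Omega(r^{1-d})$ of the progressions in direction $e_1$ cross the kink of $u_0$ within $1/(4d)$ of the midpoint of $J$. On each of them, $\sum D(z;re_1)\ge(1-O(\delta))r$. This proves the first bound for small $\delta$.

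Let $\ell$ be the affine utility of the entry chosen at $z$. By convexity,
$$0\le u-\ell\le\sum_iD(z;8dre_i)\quad\text{on }z+[-8r,8r]^d.$$
Hence $\omega_z\lesssim r^{-1}\sum_iD(z;8dre_i)$. Each progression contributes $O(r)$ to the sum of second differences, which proves the second bound. ∎

Call $z$ *fat* if $\omega_z>0$ and $K_z$ contains a ball of radius $\tau\omega_z$. Otherwise call it *thin*.

**Lemma 2.12 (Fat cells).** *$\sum_{z\text{ fat}}\omega_z\le\tau^{-O(1)}m^{1-1/d}$.*

*Proof.* Let $\eta=7\sqrt d\,r$. By (1), every $q\in K_z$ and every $y$ satisfy
$$u(y)\ge u(z)+q\cdot(y-z)-\eta\omega_z.\tag{4}$$
Split the fat points into $\tau^{-O(1)}$ classes, so that points in one class are at distance at least $2\eta/\tau$. Let $c_z$ be the center of the ball in $K_z$.

For $z\neq z'$ in one class, put $v=(z'-z)/|z'-z|$. Apply (4) at $z$ with $q=c_z+\tau\omega_zv$, and symmetrically at $z'$. This gives
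$$c_z\cdot v+\frac{\tau\omega_z}2\le\frac{u(z')-u(z)}{|z'-z|}\le c_{z'}\cdot v-\frac{\tau\omega_{z'}}2.\tag{5}$$
So the balls of half the radius have disjoint interiors. They lie in $[0,1]^d$, and hence $\sum\omega_z^d\lesssim\tau^{-d}$ within the class.

If $z$ and $z'$ choose the same entry, with allocation $q^0$, then the middle term of (5) is $q^0\cdot v$. The vectors $(c_z-q^0)/\omega_z$ and $(c_{z'}-q^0)/\omega_{z'}$ are then at distance at least $\tau$, and both lie in the unit ball. So the class has at most $(1+2/\tau)^dm$ points. Hölder's inequality finishes the proof. ∎

**Lemma 2.13 (Thin cells).** *If $z$ is thin, then $\kappa_z\lesssim(R/\sigma)^2\,\Sigma_z+r\omega_z/W$.*

*Proof.* We may assume $\omega_z>0$.

*Local coordinates.* By Lemma 2.7 there is a grid point $x^0$ within $O(Lh)$ of $z$ whose indices $j_1,\dots,j_d$ are all unmarked. Define coordinates $\xi$ by $x_k=x_k^0+h\xi_k/\Phi'(x_k^0)$. Within the cell, the grid value $a_{j_k+l}$ sits at $g_k(l)+o(1)$, where
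$$g_k(l)=l-\theta\chi_{j_k+l}.$$
All points used below lie in $B_z$.

Let $U(\xi)=u(x)-q(z)\cdot x$. This function is $h\omega_z$-Lipschitz on the cell. By John's ellipsoid theorem, $K_z$ has width at most $2d\tau\omega_z$ in some direction. So there is a vector $v$ with $\|v\|_\infty=1$ along which $U$ has slope $O(\tau h\omega_z)$ throughout the cell. Fix $i$ with $|v_i|=1$.

By Dirichlet's simultaneous approximation theorem, there are an integer $1\le t\le W$ and $w\in\mathbb Z^d$ with $\|tv-w\|_\infty\le1/Q$. Then $w_i\ne0$, $\|w\|_\infty\le W$, and $\|ntv-nw\|_\infty\le\sigma/2$ for $0\le n\le L$.

*Sliding a segment off the grid.* The *corner simplex* of a grid point $x$ is $\mathrm{conv}(x,x^1,\dots,x^d)$. On it, $u$ exceeds the utility of the entry of $x$ by at most $\max_ks_k(x)$. So second differences inside a corner simplex of the cell are at most $2\Sigma_z$.

Consider a point $\xi$ with $|\xi_i|\le4R$ and $\xi_k=2\sigma$ for all $k\ne i$. We claim that, for some $0\le n\le L$, the segment $\xi+ntv+[-\sigma,\sigma]e_i$ lies in one corner simplex.

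For a point of this segment, let $o_k\ge 0$ be its offset above the preceding grid value in coordinate $k$. Let $\bar o$ be its distance to the next grid value in coordinate $i$. All gaps lie in $[1/2,2]$. It therefore suffices that the segment crosses no grid value and that $4\sum_{k\ne i}o_k\le\bar o$. There are three cases.

1. *$\xi_i$ is at distance at least $\theta/2$ from every $g_i(l)$.* Take $n=0$. Then $o_k=2\sigma$ for $k\ne i$, and $\bar o\ge\theta/4$.
2. *$|\xi_i-g_i(l)|<\theta/2$ and $j_i+l$ is unmarked.* Choose $n$ with $j_i+l+nw_i$ marked. Then $o_i\in[\theta/4,2\theta]$ and $\bar o\ge1/2$, while $o_k\in[\sigma,2\theta]$ for $k\ne i$.
3. *$|\xi_i-g_i(l)|<\theta/2$ and $j_i+l$ is marked.* Choose $n$ such that $j_i+l+nw_i$ and all $j_k+nw_k$ with $k\neq i$ are unmarked. This is possible because each coordinate excludes fewer than $L/d$ values of $n\in\{1,\dots,L\}$. Then $\bar o\in[\theta/4,2\theta]$, and $o_k\in[\sigma,3\sigma]$ for $k\ne i$.

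In each case the sufficient condition holds, which proves the claim.

*Summing.* The translation by $ntv$ changes $U$ by $O(\tau Rh\omega_z)$. So the second difference of $U$ at $\xi$ with step $\sigma e_i$ is at most $2\Sigma_z+O(\tau r\omega_z)$. The second difference with step $4Re_i$, centered at $\xi_i=0$, is a nonnegative combination of these with total weight $(4R/\sigma)^2$.

The step $4Re_i$ has length at least $2r$ in the original coordinates, and shortening it only decreases the second difference. Moving the center to $z$ costs $O(Lh\omega_z)=O(r\omega_z/W)$. The lemma follows because $\tau R^2/\sigma^2=1/W$. ∎

*Proof of Theorem 2.6.* Every grid point lies in $O(1)$ cells. Lemmas 2.10–2.13 and $h=r/R$ therefore give
$$r^{2-d}\lesssim\sum_z\kappa_z\lesssim\tau^{-O(1)}r\,m^{1-1/d}+\Big(\frac{R^d\gamma}{\sigma^2}+\frac1W\Big)r^{2-d}.$$
The bracket tends to $0$ as $L\to\infty$. Fix $L=L(d)$ large enough that the last term is absorbed by the left side. All parameters except $h$ now depend only on $d$, and we obtain $m=\Omega(h^{-d})$. Finally, let $N$ be the largest multiple of $P$ with $\delta\gamma h\ge\varepsilon$, so that $h=\Theta(\varepsilon)$. ∎

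## 3 Improved Lower Bound when $d$ Grows

The constant in Theorem 2.6 decays very quickly with $d$. A different instance gives a uniform bound. In this section, all hidden constants are absolute.

**Theorem 3.1 (Lower bound for many goods).** *There is a constant $c$ such that $\mathsf C(d,\varepsilon)\ge\varepsilon^{-d/900}$ for all $d\ge2$ and $0<\varepsilon\le d^{-c}$.*

With the upper bound of [BGN17], this gives $\log\mathsf C(d,\varepsilon)=\Theta(d\log(1/\varepsilon))$ in that range. Theorem 2.6 covers $d=2$, so we assume $k=d-2\ge1$.

### 3.1 Preparation

**Hard instance.** Put $a=2k^2$ and $\Lambda=\varepsilon^{-1/2}$. The values $Y_1,\dots,Y_k,A,B$ are independent.

- Each $Y_i$ has density $c_0e^{-y^2}$ on $[0,1)$ and an atom of mass $c_0/e$ at $1$. Normalization gives $0.89<c_0<0.9$.
- $A$ lies in $[a,a+k]$, with tail $\bar F(t)=\Pr[A\ge t]=\exp\big(-\int_a^t4(s-a)s^{-1}ds\big)\ge1/e$ on this interval. In particular, it has an atom at $a+k$.
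- $B$ has density $f(b)=\frac k{k+1}b^{k-1}\Lambda^{-k}$ on $[0,\Lambda)$ and an atom of mass $\frac k{k+1}$ at $\Lambda$.

Fixing $B=b$ in a mechanism gives a *slice*. This is a convex function $w\ge0$ of $(t,y)\in[a,a+k]\times[0,1]^k$, together with subgradients $(q_A,q_Y)\in[0,1]^{k+1}$. Define
$$\mathcal R=\mathbb E\big[Aq_A+Y\cdot q_Y-(k+1)w\big],\qquad t^*(y)=a+\frac{2k+1}4-\frac{|y|^2}2.$$
Note that $a+\frac14\le t^*(y)<a+k$.

Let $w^*(t,y)=(t-t^*(y))^+$. Its allocation is $(1,y)$ when $t\ge t^*(y)$. When $t<t^*(y)$, it allocates exactly the goods with $y_i=1$. These are subgradients of $w^*$ on the box, and the resulting prices are nonnegative. Let $\mathcal R^*$ be the value of $\mathcal R$ for this slice.

**Lemma 3.2 (The optimal slice is curved).** *Every slice has deficit $\Delta=\mathcal R^*-\mathcal R\ge0$. If $\Delta\le1$, then $\mathrm{err}(y)=|w(a+k,y)-w^*(a+k,y)|$ satisfies $\mathbb E[\mathrm{err}(Y)]\le3\sqrt\Delta$.*

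*Proof.* Integration by parts in $y_i$ gives
$$\mathbb E[Y_iq_i]=\mathbb E[(2Y_i^2-1)w]+\tfrac{c_0}e\,\mathbb E[q_i\mid Y_i=1].$$
After summing over $i$, the coefficient of $w$ in $\mathcal R$ is $-4(t^*(Y)-a)$. The density of $A$ at $t$ is $4(t-a)\bar F(t)/t$, and $\mathbb E_A[w]=w(a,y)+\int q_A\bar F\,dt$. Hence
$$\mathcal R=\mathcal T+\mathbb E\Big[-4(t^*-a)\,w(a,Y)+4\int_a^{a+k}q_A(t,Y)\,\bar F(t)\,(t-t^*)\,dt\Big].$$
Here $\mathcal T$ is a nonnegative combination of allocation probabilities of goods whose values are at their top atoms. The slice $w^*$ maximizes every term, so $\Delta\ge0$.

Let $\mu(y)=\int|q_A-\mathbf 1[t\ge t^*]|\,dt$. The integrand is at most $1$, so $\int|q_A-\mathbf 1[t\ge t^*]|\,|t-t^*|\,dt\ge\mu^2/4$. Thus
$$\Delta\ge\mathbb E\big[w(a,Y)+\mu(Y)^2/e\big].$$
Since $\mathrm{err}(y)\le w(a,y)+\mu(y)$, we get $\mathbb E[\mathrm{err}]\le\Delta+\sqrt{e\Delta}\le3\sqrt\Delta$. ∎

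**Lemma 3.3 (Revenue controls the slices).** *There is a number $V$ such that every mechanism earns at most $V-\int f(b)\Delta(b)\,db$, while $\mathrm{Rev}\ge V-O(k^3/\Lambda)$. Here $\Delta(b)$ is the deficit of the slice at $b$.*

*Proof.* For fixed $(A,Y)$, integration by parts gives
$$\int_0^\Lambda b\,q_Bf\,db=\tfrac k{k+1}u(\Lambda)-k\int_0^\Lambda uf\,db.$$
The revenue therefore equals
$$\tfrac k{k+1}\,\mathbb E\big[\Lambda q_B+Aq_A+Y\cdot q_Y\mid B=\Lambda\big]+\int f(b)\,\mathcal R(b)\,db.$$
This proves the first claim with $V=\frac k{k+1}\mathbb E[\Lambda+A+\sum_iY_i]+\frac1{k+1}\mathcal R^*$.

Now offer the entries of $w^*$, without the good $B$, and also the bundle of all goods at price $\Lambda+a$. At $B=\Lambda$ the bundle gives utility at least $t-a\ge w^*$, so the first term above attains its maximum. For $b<\Lambda-2k$ the bundle has negative utility, so $\Delta(b)=0$. The remaining values of $b$ have probability at most $2k/\Lambda$. For them $u\le2k$, and so $\Delta(b)=O(k^2)$. ∎

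### 3.2 Proof of Theorem 3.1

For large $c$ we have $\mathrm{Rev}\le\Lambda+a+2k\le2\Lambda$. Suppose a mechanism with $m$ entries, counting the null entry, earns at least $(1-2\varepsilon)\mathrm{Rev}$. Lemma 3.3 gives $\int f\Delta=O(k^3\sqrt\varepsilon)$. So some slice has $\Delta=O(k^4\sqrt\varepsilon)\le\varepsilon^{1/4}$.

Put $s=\varepsilon^{1/16}$. On this slice, $\mathbb E[\mathrm{err}]\le3s^2$ by Lemma 3.2. Let $q(y)$ be the allocation of the first $k$ goods at $t=a+k$, and let $J=[1/4,3/4]$.

Up to a constant, $w^*(a+k,y)$ equals $|y|^2/2$. For $y_i\in J$, convexity places $q_i(y)$ between the backward and forward difference quotients of $w$ with step $s$. Hence
$$|q_i(y)-y_i|\le\frac s2+\frac{\mathrm{err}(y-se_i)+\mathrm{err}(y)+\mathrm{err}(y+se_i)}s.$$
The density of $Y_i$ varies by a factor of at most $e$. Therefore $\mathbb E\big[|q_i(Y)-Y_i|;\,Y_i\in J\big]\le20s$.

Say that $i$ *matches* if $Y_i\in J$ and $|q_i(Y)-Y_i|\le160s$. We have $\Pr[Y_i\in J]\ge1/4$, so by Markov's inequality each $i$ matches with probability at least $1/8$. Consequently, with probability at least $1/16$, at least $k/16$ indices match.

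For a fixed allocation vector, independence bounds the probability of that many matches by $2^k(320s)^{k/16}$. A union bound over the entries gives
$$m\ge2^{-k-4}\,320^{-k/16}\,\varepsilon^{-k/256}\ge1+\varepsilon^{-k/300}$$
for large $c$. Since $k\ge d/3$, the theorem follows. ∎

## 4 Conclusion

For a fixed number $d\ge2$ of independent goods, the worst-case menu size is $\Theta(\varepsilon^{-d})$. For $\varepsilon\le d^{-c}$ it is $\varepsilon^{-\Theta(d)}$, uniformly in $d$.

Two questions are not settled here. Our hard distributions depend on $\varepsilon$, unlike the one in [Gon18], and we do not determine the slowest rate for a single distribution. We also do not know whether the uniform bound can be sharpened to $(\varepsilon\cdot\mathrm{poly}(d))^{-d}$.

## Appendix A: Proof of Lemma 2.9

We use the notation of Section 2.2. Let $\rho(x)=\sum_i\Phi(x_i)$ and $\rho_0=(d-1)\Phi(2)$. Define $G$ by $G(\rho_0)=0$ and
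$$G'(t)=\frac1{(1+2\delta)\big(1+e^{-\lambda(t-\rho_0-\delta)}\big)}.$$
Then $0<G''\le\lambda G'$ and $|G'''|\le\lambda G''$. Put $U=G\circ\rho$. For a grid point $x$, let
$$\bar q_i(x)=\frac{U(x^i)-U(x)}{|x^i-x|},$$
using $a_{N+1}$ when $x_i=2$. Since $\Phi'\le1+2\delta$ on $[1,3]$, we have $\bar q_i(x)\in[0,1]$.

**Lemma A.1 (Forward differences are subgradients).** *For all grid points $x,y$, we have $U(y)\ge U(x)+\bar q(x)\cdot(y-x)$.*

*Proof.* Let $\nu\in\mathbb Z^d$ be the indices of $y$ minus those of $x$, and let $|\nu|$ be its $\ell_1$ norm. Equality holds for $\nu\in\{0,e_1,\dots,e_d\}$, so exclude these cases. Let $x_i^+$ be the grid value after $x_i$, and put
$$t_i=\frac{y_i-x_i}{x_i^+-x_i},\qquad\eta_i=\Phi(y_i)-\Phi(x_i),\qquad\Delta_i=\Phi(x_i^+)-\Phi(x_i).$$
Since $\Phi$ is quadratic and all gaps are at least $h/2$,
$$E_i:=\eta_i-t_i\Delta_i=\tfrac\delta2(y_i-x_i)(y_i-x_i^+)\ge\tfrac{\delta h^2}8\,\nu_i(\nu_i-1).$$

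Write $\rho=\rho(x)$, $g=G''(\rho)$ and $b(t)=G(\rho+t)-G(\rho)-G'(\rho)t$. The bound on $G'''$ places $b(t)$ between $\frac g2t^2e^{-\lambda|t|}$ and $\frac g2t^2e^{\lambda|t|}$. We must show that
$$G'(\rho)\sum_iE_i+b\Big(\sum_i\eta_i\Big)-\sum_it_i\,b(\Delta_i)\ge0.$$
Divide this expression by $gh^2/2$. The first term is then at least $\frac\delta{4\lambda}\sum_i\nu_i(\nu_i-1)$.

Suppose first that $|\nu|\ge d(1+32\lambda/\delta)$. Since $\sum_i\nu_i(\nu_i-1)\ge|\nu|^2/d-|\nu|$, the first term is at least $8|\nu|$. The second is nonnegative. The third is at least $-8|\nu|$, because $|t_i|\le4|\nu_i|$ and $b(\Delta_i)\le gh^2$.

Otherwise $\nu$ is bounded independently of $h$, and $E_i=o(h)$. The last two terms then equal
$$\Big(\sum_i\frac{\eta_i}h\Big)^2-\sum_i\frac{\eta_i\Delta_i}{h^2}+o(1).$$
We have $|\eta_i/h-\nu_i|\le\theta$ and $|\Delta_i/h-1|\le\theta$. With $S=\sum_i\nu_i$, this quantity is therefore at least $S(S-1)-6d\theta|\nu|$. Moreover,
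$$\sum_i\nu_i(\nu_i-1)+S(S-1)\ge|\nu|/d.$$
If $\nu\in\{0,1\}^d$, this holds because $S=|\nu|\ge2$. If not, the first sum is at least $\sum_{\nu_i\notin\{0,1\}}|\nu_i|\ge|\nu|/d$.

Both summands are nonnegative and $\delta/(4\lambda)\le1$. So the whole expression is at least $\big(\frac\delta{4d\lambda}-6d\theta\big)|\nu|$. This is nonnegative for large $L$, since $\lambda\theta=L^{-1/2}$. ∎

*Proof of Lemma 2.9.* On the grid, let $u=\max(U,0)$. Let $q(x)=\bar q(x)$ if $\rho(x)\ge\rho_0$, and $q(x)=0$ otherwise. Then raise $q_i(x)$ to $1$ whenever $x_i=2$.

By Lemma A.1, $u(y)\ge u(x)+q(x)\cdot(y-x)$ for all grid points $x,y$. Raising a coordinate preserves this inequality, because $y_i\le2$. Taking $y=(1,\dots,1)$ shows that the prices $q(x)\cdot x-u(x)$ are nonnegative. These entries and the null entry thus form a menu in which every grid type can choose its own entry.

We have $q_i=1$ when $x_i=2$. When $x_i=1$, we have $\rho(x)\le\rho_0$ and hence $u=0$. So only slacks contribute to $\mathrm{Loss}$. On each grid line, the slack vanishes except possibly at the one edge with $\rho(x)<\rho_0<\rho(x^i)$. There it is at most $2h\,G'(\rho_0+2h)\le4\gamma^2h$. Hence $\mathrm{Loss}\le8\gamma^2h\le\delta\gamma h$ for large $L$.

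Finally, $\rho(x)-\rho_0\ge1-\sum_i(2-x_i)-d\delta/2$. Also $G'\ge1-O(\delta)$ beyond $\rho_0+2\delta$, since $e^{-\lambda\delta}=\gamma^2\le\delta$. Therefore $u\ge u_0-O(\delta)$ on the grid. ∎
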